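\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\square$}
\newcommand{\sect}[1]{\par\bigskip\noindent{\bf #1}\par\nobreak}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par{\sl Proof.}\ }
\begin{document}
\parskip=0.1in
\baselineskip 15pt

\centerline{\bf RAMSEY CLASSES OF NORMED SPACES AND CROSS PRODUCTS}

\medskip\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract}

{\narrower\sl
Let $\C$ be a closed hereditary class of finite dimensional real normed spaces
of unbounded dimension, any two of which embed in a third. We show that $\C$
has the approximate Ramsey property if and only if it consists of the finite
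dimensional subspaces of $L_p$ for some $p\in[1,\infty]$ other than
$4,6,8,\dots$. We also show that the Gurarij space and the spaces $L_p$,
$p\ne4,6,8,\dots$, are the only separable Fra\"{\i}ss\'e Banach spaces with
amenable isometry group. Amenability is not needed if the space fails to be
uniformly convex, or if it is stable. In all these cases this answers a question
of Ferenczi, Lopez-Abad, Mbombo and Todorcevic. The main step is to produce
overlapping fibers in the dual of a homogeneous space.\par}

\sect{1. Introduction}

By a {\it class} we mean a family $\C$ of finite dimensional real normed spaces
of unbounded dimension which is closed under isometries, subspaces and limits in
the Banach--Mazur distance, and in which any two members embed isometrically in a
third. Write $\Emb(E,F)$ for the set of linear isometric embeddings of $E$ into
$F$, with the operator norm distance. We call $\C$ a {\it Ramsey class} if it has
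the approximate Ramsey property: for all $E,F\in\C$ and $\eps>0$ there is
$K\in\C$ such that every 1-Lipschitz function $c:\Emb(E,K)\to[0,1]$ oscillates by
at most $\eps$ on a set of the form
$$\gamma\circ\Emb(E,F),\qquad \gamma\in\Emb(F,K).$$
Our aim is to find all Ramsey classes, and to apply the same method to the
homogeneous Banach spaces associated with them.

For $1\le p\le\infty$ let $\A_p$ be the class of finite dimensional subspaces of
$L_p=L_p[0,1]$, so that $\A_\infty$ contains every finite dimensional space. The
Ramsey property of $\A_2$ comes from the work of Gromov and Milman \cite{GM}.
Barto\v sov\'a, Lopez-Abad, Lupini and Mbombo \cite{BLLM} proved it for
$\A_\infty$. Ferenczi, Lopez-Abad, Mbombo and Todorcevic \cite{FLMT} proved it for
$\A_p$ when $p\ne4,6,8,\dots$ (see also Giordano and Pestov \cite{GP}).

The authors of \cite{FLMT} call an infinite dimensional Banach space $X$
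{\it Fra\"{\i}ss\'e} if for all $n$ and $\eps>0$ there is $\delta>0$ with the
following property: if $E\subset X$ has dimension $n$ and $S,T:E\to X$ distort
norms by a factor of at most $1+\delta$, then $\|gS-T\|\le\eps$ for some
surjective isometry $g$ of $X$. The Gurarij space and the spaces $L_p$,
$1\le p<\infty$, $p\ne4,6,8,\dots$, are Fra\"{\i}ss\'e. The isometry group of a
separable Fra\"{\i}ss\'e space is extremely amenable exactly when its finite
dimensional subspaces form a Ramsey class. It is asked in \cite{FLMT} whether there
are any other separable Fra\"{\i}ss\'e spaces. This is a multidimensional relative
of Mazur's rotation problem, and we refer to the survey \cite{CFR} for its
background.

It was known that a Fra\"{\i}ss\'e space contains $\ell_2$ isometrically, and that
a separable one without finite cotype is the Gurarij space \cite{FLMT}. Ferenczi
and Lopez-Abad \cite{FL} introduced envelopes of subspaces as a tool for the
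problem, and C\'uth, de Rancourt and Doucha \cite{CRD} found further examples for
a weaker notion of homogeneity. As far as we know, it was open whether the list of
examples is complete even among spaces with extremely amenable isometry group, or
among nonreflexive spaces.

We use an idea of Li and Randrianantoanina \cite{LR}. In their study of isometries
of cross products, they call a set of coordinates a fiber if it influences an
absolute norm only through the norm of the vector it carries. They deduce from a
theorem of Bohnenblust \cite{Bo} that overlapping fibers occur only in $\ell_p$
sums. We shall see that the Ramsey property produces cross products, and that
homogeneity then produces overlapping fibers for a norm spanned by supporting
functionals. This makes the duality map additive on $\ell_p$ sums, which is enough
to recognize $L_p$.

The outcome is that {\it the classes $\A_p$, $p\ne4,6,8,\dots$, are the only Ramsey
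classes} (Theorem 5.2). Moreover, {\it a separable Fra\"{\i}ss\'e space is one of
the known examples if its isometry group is amenable, if it is not uniformly
convex, or if it is stable in the sense of Krivine and Maurey} (Theorem 5.4). We do
not settle the question of \cite{FLMT} in the remaining case, that of a uniformly
convex space which is not stable and whose isometry group is not amenable.

Section 2 recalls fibers and attaches a homogeneous space to every class with the
amalgamation property. In Section 3 we show that only two such classes fail to be
superreflexive. In Section 4 we treat the superreflexive classes which are closed
under a cross product. In Section 5 we construct cross products and prove the two
classification theorems.

Throughout, scalars are real, isometries are linear, and isometry groups carry the
strong operator topology.

\sect{2. Fibers and Homogeneous Spaces}

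A norm $N$ on $\R^n$ is {\it absolute} if it depends only on the moduli of the
coordinates. We always assume that the standard unit vectors have norm 1. The
{\it cross product} $N(Y_1,\dots,Y_n)$ is the space $Y_1\times\dots\times Y_n$ with
the norm $N(\|y_1\|,\dots,\|y_n\|)$.

\head{Definition 2.1} (\cite{LR})
A nonempty proper subset $S$ of $\{1,\dots,n\}$ is a {\it fiber} of $N$ if, for $a$
supported in $S$ and $b$ supported outside $S$, the number $N(a+b)$ is determined
by $N(a)$ and $b$.

We need the following case of \cite[Proposition 2.2]{LR}. It amounts to
Bohnenblust's solution \cite{Bo} of the equation $f(f(a,b),c)=f(a,f(b,c))$.

\head{Proposition 2.2} {\sl Let $N$ be a permutation invariant absolute norm on
$\R^3$ for which $\{1,2\}$ and $\{2,3\}$ are fibers. Then $N$ is the $\ell_s$ norm
for some $s\in[1,\infty]$.}

\head{Definition 2.3}
A class $\C$ is an {\it amalgamation class} if for all $E,F_1,F_2\in\C$ and
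$\alpha_i\in\Emb(E,F_i)$ there are $F\in\C$ and $\beta_i\in\Emb(F_i,F)$ with
$\beta_1\alpha_1=\beta_2\alpha_2$. It is {\it closed under a cross product} if there
is an absolute norm $N$ on $\R^2$ such that $N(E,F)\in\C$ for all $E,F\in\C$. A
{\it $\C$-space} is a Banach space whose finite dimensional subspaces all belong
to $\C$.

We shall often {\it pass to the limit} in the following sense. Let $(T_\alpha)$ be
a net of linear maps from subspaces of a vector space $V$ into $\C$-spaces, such
that for each $v\in V$ the vectors $T_\alpha v$ are eventually defined and bounded.
Take the limit of $\|T_\alpha v\|$ along an ultrafilter containing the tails of the
net. This is a seminorm on $V$. Since $\C$ is closed, the associated Banach space
is a $\C$-space.

The next statement is the usual construction of a homogeneous universal structure
(cf.\ \cite{Jo}).

\head{Proposition 2.4} {\sl For every amalgamation class $\C$ there is a $\C$-space
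$M$ such that
\begin{itemize}
\item[{\rm(a)}] every separable $\C$-space embeds isometrically in $M$;
\item[{\rm(b)}] every isometry between separable subspaces of $M$ extends to a
surjective isometry of $M$;
\item[{\rm(c)}] if $Y_0\subset Y$ are separable $\C$-spaces, every isometric
embedding of $Y_0$ into $M$ extends to one of $Y$.
\end{itemize}}

\pf Any two $\C$-spaces can be amalgamated over a common subspace: amalgamate
their finite dimensional subspaces and pass to the limit.

Let $Y$ be a $\C$-space. Well-order the isometries between subspaces of $Y$, and
attach a new copy of $Y$ along each of them, taking completed unions at limit
stages. This gives a $\C$-space $Y'\supset Y$ in which each of these isometries
extends to an isometric embedding of $Y$. Let $Y^+$ be the completed union of
$Y\subset Y'\subset Y''\subset\cdots$. By extending a map and its inverse
alternately, we can extend every isometry between subspaces of $Y$ to a surjective
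isometry of $Y^+$.

Choose a $\C$-space $M_0$ containing all separable $\C$-spaces. Put
$M_{\alpha+1}=M_\alpha^+$, take completed unions at limit ordinals, and let
$M=\bigcup_{\alpha<\omega_1}M_\alpha$. Each separable subspace of $M$ lies in some
$M_\alpha$, and a surjective isometry of $M_{\alpha+1}$ extends step by step to $M$.
This proves (a) and (b), and (c) follows from them. \qed

From now on $M$ denotes such a space for the class under discussion.

\sect{3. Classes That Are Not Superreflexive}

No cross product is assumed in this section. We work instead with the intersection
properties of balls studied by Lindenstrauss \cite{Lin} and Lima \cite{L1,L2}.

\head{Definition 3.1}
A vector $z$ is a {\it median} of $x$ and $y$ if
$$\|z\|+\|x-z\|=\|x\|,\quad \|z\|+\|y-z\|=\|y\|,\quad
\|x-z\|+\|y-z\|=\|x-y\|.$$
A space {\it has medians} if every pair of its vectors has one. A $k$-tuple
$(x_1,\dots,x_k)$ with sum zero {\it splits} if there are vectors $z_{ij}=-z_{ji}$
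such that $x_i=\sum_jz_{ij}$ and $\|x_i\|=\sum_j\|z_{ij}\|$ for all $i$.

For example, in $L_1$ the pointwise median of $0,x,y$ is a median of $x$ and $y$.
The proof of the next lemma starts from the known way of representing planes in a
nonreflexive space (cf.\ \cite{DJL}). The point is that this representation
carries medians with it.

\head{Lemma 3.2} {\sl Suppose that $M$ is not superreflexive.
\begin{itemize}
\item[{\rm(a)}] $M$ has medians.
\item[{\rm(b)}] Let $\dim E=2$, and let $R_k:E\to M$ be linear maps with
$\|R_kv\|\to\|v\|$ for all $v\in E$. Then, along a subsequence, there are
$j_k\in\Emb(E,M)$ with $\|j_k-R_k\|\to0$.
\end{itemize}}

\pf By \cite{SS,JS}, for all $n$ and $\eps>0$ a space which is not superreflexive
contains unit vectors $u_1,\dots,u_n$ with
$\|\sum_{i\le k}u_i-\sum_{i>k}u_i\|>n-\eps$ for $1\le k\le n$. Passing to the limit
and using Proposition 2.4(a), we obtain unit vectors in $M$ such that
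\begin{equation}\label{james}
\Bigl\|\sum_{i\le k}u_i-\sum_{i>k}u_i\Bigr\|=n,\qquad 1\le k\le n.
\end{equation}
A norming functional of the vector in (\ref{james}) equals $1$ on $u_1,\dots,u_k$
and $-1$ on the other $u_i$. Hence $\|\sum a_iu_i\|=\sum|a_i|$ whenever the sequence
$(a_i)$ changes sign at most once. Now pass to the limit, as $n\to\infty$, in the
maps
$$f\longmapsto\sum_{i=1}^n\Bigl(\int_{(i-1)/n}^{i/n}f\Bigr)u_i .$$
We get a contraction $T:L_1\to M$ which preserves the norm of every function with
at most one change of sign.

Every norm on $\R^2$ has the form $\|Sv\|_{L_1}$, where
\begin{equation}\label{plane}
Sv=m\,(v_1\cos\theta+v_2\sin\theta),\qquad m>0,\quad
\theta:[0,1]\to[0,\pi]\ \hbox{ nondecreasing}.
\end{equation}
For a polygonal norm this holds because the dual ball is a sum of segments. The
general case follows from Helly's selection theorem, since $2m/\pi$ is the average
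of the norm over the Euclidean circle. Each function $Sv$ changes sign at most
once, so $\|TSv\|=\|Sv\|$.

To prove (a), we may assume that $x,y\in M$ span a plane $E$. Represent its norm by
(\ref{plane}). There is a surjective isometry $g$ of $M$ such that $gTS$ is the
inclusion of $E$. Let $z$ be a median of $Sx$ and $Sy$ in $L_1$. Since $gT$ is a
contraction, $gTz$ satisfies the three conditions of Definition 3.1 with $\le$ in
place of $=$. The triangle inequality gives equality.

To prove (b), represent the norms $\|R_k\cdot\|$, for large $k$, by maps $S_k$ as in
(\ref{plane}). By Helly's theorem a subsequence converges to a map $S$ of the same
form, and $S$ is isometric on $E$. Write $R_k=g_kTS_k$ with surjective isometries
$g_k$ of $M$, and put $j_k=g_kTS$. \qed

The following two lemmas are in substance due to Lima \cite{L1,L2}. We include
their short proofs.

\head{Lemma 3.3} {\sl Let $Y$ have medians. Then every triple in $Y$ with sum zero
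splits. If $Y$ contains no isometric copy of $\ell_\infty^3$, then so does every
quadruple with sum zero.}

\pf Run once through the pairs $i<j$. Let $z_{ij}$ be a median of the current
vectors $x_i$ and $-x_j$, and replace $x_i,x_j$ by $x_i-z_{ij}$, $x_j+z_{ij}$. Both
norms decrease by $\|z_{ij}\|$, and the new vectors satisfy
$\|x_i+x_j\|=\|x_i\|+\|x_j\|$. By the triangle inequality, the later steps preserve
this equality. We end with vectors $r_i$ such that $\sum r_i=0$ and
$\|r_i+r_j\|=\|r_i\|+\|r_j\|$ for all $i,j$. It suffices to show that they vanish.

For a triple, each $\|r_i\|$ is the sum of the other two norms, so all three are
zero. For a quadruple, the sum of any two norms equals the sum of the other two, so
the four norms are equal. Suppose that they equal 1, and put $e_j=(r_1+r_j)/2$ for
$j=2,3,4$. These are unit vectors, and each sum $\pm e_2\pm e_3\pm e_4$ is one of
the unit vectors $\pm r_i$. Hence they span $\ell_\infty^3$. \qed

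\head{Lemma 3.4} {\sl Let $Y$ be a Banach space with medians. Then $Y^*$ has
medians. If $Y$ contains no isometric copy of $\ell_\infty^3$, then $Y^{**}$ is
isometric to a space $L_1(\mu)$.}

\pf Suppose that all $k$-tuples with sum zero split. Let $f_i\in Y^*$ and $r_i\ge0$
satisfy $\|f_i-f_j\|\le r_i+r_j$. If $\sum x_i=0$, then
$$\sum_if_i(x_i)=\sum_{i<j}(f_i-f_j)(z_{ij})\le\sum_ir_i\|x_i\|.$$
By the Hahn--Banach theorem there are $h_i\in Y^*$ with $\|h_i\|\le r_i$ and
$\sum h_i(x_i)=\sum f_i(x_i)$ whenever $\sum x_i=0$. Thus $f_i-h_i$ does not depend
on $i$. We have shown that any $k$ pairwise intersecting closed balls of $Y^*$ have
a common point.

For $k=3$, apply this to the three mutually tangent balls centered at $0,f_1,f_2$.
The common point is a median of $f_1$ and $f_2$. For $k=4$, use Lindenstrauss's
theorem \cite{Lin}: if any four pairwise intersecting closed balls of a real Banach
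space have a common point, then its dual is a space $L_1(\mu)$. \qed

\head{Theorem 3.5} {\sl Let $\C$ be an amalgamation class for which $M$ is not
superreflexive. Then $\C=\A_1$ or $\C=\A_\infty$.}

\pf Suppose first that $\ell_\infty^3\notin\C$. By Lemmas 3.2 and 3.4, $M$ embeds
in a space $L_1(\mu)$, so $\C\subset\A_1$. The vectors in (\ref{james}) satisfy
$\|u_i\pm u_j\|=2$ for $i\ne j$. They are therefore disjoint in $L_1(\mu)$ and span
$\ell_1^n$. Hence $\C=\A_1$.

Now let $\ell_\infty^3\in\C$. We claim that $M^*$ does not contain $\ell_\infty^3$.
If it does, there is a quotient map $Q:M\to\ell_1^3$ of norm 1 with right inverses
$R_k$ such that $\|R_k\|\to1$. Let
$$E=\{t\in\ell_1^3:\ t_1+t_2+t_3=0\}.$$
By Lemma 3.2(b) there are $j_k\in\Emb(E,M)$ such that $Qj_k$ tends to the inclusion
of $E$. On $E$ we have $\|t\|_1=2\|t\|_\infty$. So, by Proposition 2.4(c), $j_k$
extends to a linear map $S_k:\R^3\to M$ with $\|S_kt\|=2\|t\|_\infty$. A cluster
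point $A$ of the maps $QS_k$ fixes $E$ pointwise and satisfies
$\|At\|_1\le2\|t\|_\infty$.

Put $w=A(1,1,1)/3$. Then $\|w\|_1\le2/3$ and
$$A(-1,1,1)=w+{\textstyle\frac23}(-2,1,1).$$
Taking the scalar product with $(-1,1,1)$, we get $-w_1+w_2+w_3+8/3\le2$. Adding
the two analogous inequalities gives $w_1+w_2+w_3\le-2$, which contradicts
$\|w\|_1\le2/3$. This proves the claim.

By Lemma 3.4, applied first to $M$ and then to $M^*$, the space $M^{***}$ is an
infinite dimensional $L_1(\mu)$. Its dual contains every $\ell_\infty^n$. By local
reflexivity $\ell_\infty^n\in\C$ for all $n$, and so $\C=\A_\infty$. \qed

\sect{4. Superreflexive Classes Closed Under a Cross Product}

This section is devoted to the following result.

\head{Theorem 4.1} {\sl Let $\C$ be an amalgamation class which is closed under a
cross product, and suppose that $M$ is superreflexive. Then $\C=\A_p$ for some
$p\in(1,\infty)$ other than $4,6,8,\dots$.}

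We first fix the exponent. Iterating the given cross product, we obtain a sequence
space with a 1-unconditional basis such that $\C$ is closed under the cross
products defined by its initial segments. By Krivine's theorem \cite{Kr}, there is
$p\in[1,\infty]$ such that, for every $n$, disjoint finitely supported vectors
$w_1,\dots,w_n$ of this space can be chosen almost isometrically equivalent to the
basis of $\ell_p^n$. The maps $(x_i)\mapsto\sum w_i\otimes x_i$ show that
$\ell_p^n(E)\in\C$ for all $E\in\C$. Thus $\C$ is closed under $\ell_p$ sums, and
$\A_p\subset\C$. By superreflexivity, $1<p<\infty$. Let $p'=p/(p-1)$.

The isometry group of $M$ is transitive on the unit sphere. A superreflexive space
with this property is uniformly convex and uniformly smooth \cite{Fi}. Hence the
duality map $J:M\to M^*$ defined by
$$\langle x,Jx\rangle=\|x\|^p,\qquad\|Jx\|=\|x\|^{p-1}$$
is a homeomorphism, and it is the gradient of $\|x\|^p/p$. Put
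$$x*y=J^{-1}(Jx+Jy).$$
This operation is continuous, satisfies $(cx)*(cy)=c(x*y)$, and is preserved by
surjective isometries of $M$. Call a closed subspace {\it $*$-closed} if it is
closed under $*$, that is, if its image under $J$ is linear. For a separable
subspace $Y$, let $\widehat Y$ be the smallest $*$-closed subspace containing $Y$.
It is again separable, and it is a form of the envelope considered in \cite{FL}.

By Proposition 2.4(b), an isometric embedding $\widehat Y\to M$ preserves $*$. It is
therefore determined by its restriction to $Y$.

Call subspaces $Y_1,\dots,Y_n$ of $M$ {\it disjoint} if
$\|\sum y_i\|^p=\sum\|y_i\|^p$ for all $y_i\in Y_i$. Vectors are disjoint if their
linear spans are.

\head{Lemma 4.2} {\sl If the separable subspaces $Y_1,\dots,Y_n$ are disjoint, then
so are $\widehat Y_1,\dots,\widehat Y_n$.}

\pf The abstract $\ell_p$ sum of the spaces $\widehat Y_i$ is a $\C$-space. By
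Proposition 2.4(c), the isometric embedding $(y_i)\mapsto\sum y_i$ of
$\ell_p(Y_1,\dots,Y_n)$ extends to this sum. The extension is the inclusion on
$Y_i$, and hence it is the inclusion on $\widehat Y_i$. \qed

Next we find the overlapping fibers.

\head{Lemma 4.3} {\sl There is $s\in[1,\infty]$ such that
$\|\sum a_iJx_i\|=\|a\|_s$ for all disjoint unit vectors $x_1,\dots,x_n$ in $M$ and
all $a\in\R^n$.}

\pf By Proposition 2.4(b), $N_n(a)=\|\sum a_iJx_i\|$ does not depend on the choice
of the disjoint unit vectors. Hence $N_n$ is a permutation invariant absolute norm.
If $(a_1,a_2)\ne0$, then
$$a_1Jx_1+a_2Jx_2=N_2(a_1,a_2)\,Jw$$
for a unit vector $w\in\widehat Y$, where $Y$ is the span of $x_1$ and $x_2$. By
Lemma 4.2, the vectors $w,x_3,\dots,x_n$ are disjoint. Therefore
\begin{equation}\label{fiber}
N_n(a_1,\dots,a_n)=N_{n-1}\bigl(N_2(a_1,a_2),a_3,\dots,a_n\bigr).
\end{equation}
In particular $\{1,2\}$ is a fiber of $N_3$, and by symmetry so is $\{2,3\}$. By
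Proposition 2.2, $N_3$ and $N_2$ are $\ell_s$ norms. The general case follows from
(\ref{fiber}). \qed

To identify $s$ we use a theorem of Pisier \cite{Pi} (see also
\cite[Chapter 13]{DJT}). If a Banach space $Z$ does not contain the spaces
$\ell_1^n$ uniformly, there is a constant $C=C(Z)$ such that
\begin{equation}\label{pisier}
\Bigl\|\sum_{i=1}^n(I-Q_i)\prod_{j\ne i}Q_j\Bigr\|\le C
\end{equation}
for every finite family of commuting norm one projections $Q_i$ on $Z$. Indeed,
Pisier shows that, after complexification, the semigroups
$\prod_i(Q_i+e^{-t}(I-Q_i))$ are uniformly bounded on a fixed sector around the
positive axis. The operator in (\ref{pisier}) is the coefficient of $e^{-t}$, and
it is recovered by integrating over a vertical segment of length $2\pi$ in the
sector.

\head{Lemma 4.4} {\sl If $x_1,\dots,x_n$ are disjoint, then
$J(\sum x_i)=\sum Jx_i$.}

\pf Let $(e_k)_{k\in\N}$ be an isometric copy in $M$ of the basis of $\ell_p$. For
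$A\subset\N$ let $Z_A$ be the smallest $*$-closed subspace containing
$\{e_k:k\in A\}$, and let $Z=Z_\N$. The union of the spaces $Z_A$ with $A$ finite is
dense in $Z$. By Lemma 4.2, pairwise disjoint sets $A$ give disjoint spaces $Z_A$.
Each permutation $\pi$ of $\N$ induces a unique surjective isometry $U_\pi$ of $Z$
with $U_\pi e_k=e_{\pi(k)}$. This is a group action, and $U_\pi Z_A=Z_{\pi(A)}$.

Fix $n\ge2$ and partition $\N$ into infinite sets $I_1,\dots,I_n$. Let $\Gamma_i$ be
the group of finitely supported permutations of $I_i$. By the mean ergodic theorem,
the averages of $U_\pi$ over the symmetric groups of finite sets increasing to $I_i$
converge strongly. The limit is a norm one projection $Q_i$ onto the fixed space of
$\Gamma_i$. These projections commute. Put $R_i=\prod_{j\ne i}Q_j$.

\smallskip\noindent
{\sl Assertion} 1. For every $z\in Z$ the vectors $R_1z,\dots,R_nz$ are disjoint.

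Given $\eps>0$, choose a finite set $A$ and $v_i\in Z_A$ with $\|R_iz-v_i\|<\eps$.
Choose $\pi_i\in\prod_{j\ne i}\Gamma_j$ so that the sets $\pi_i(A\setminus I_i)$ miss
$A$ and one another. Then the sets $\pi_i(A)$ are pairwise disjoint, so the vectors
$U_{\pi_i}v_i$ are disjoint. Since $U_{\pi_i}$ fixes $R_iz$, we have
$\|R_iz-U_{\pi_i}v_i\|<\eps$. Now let $\eps\to0$.

\smallskip\noindent
{\sl Assertion} 2. We have $s\ge p'$.

If $u=Q_1\cdots Q_nz$, then $R_1u=R_2u=u$, so $u=0$ by Assertion 1. Thus the
operator in (\ref{pisier}) is $\sum R_i$, and Assertion 1 gives
$$\Bigl(\sum_i\|R_iz\|^p\Bigr)^{1/p}\le C\|z\|,\qquad z\in Z.$$
Pick $k_i\in I_i$. The functional $Je_{k_i}$ is invariant under $\Gamma_j$ for
$j\ne i$, so
$$\Bigl\langle z,\sum_iJe_{k_i}\Bigr\rangle=\sum_i\langle R_iz,Je_{k_i}\rangle
\le\sum_i\|R_iz\|\le Cn^{1/p'}\|z\|.$$
The functional $\sum Je_{k_i}$ attains its norm on $Z$, because $Z$ is $*$-closed.
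By Lemma 4.3, $n^{1/s}\le Cn^{1/p'}$. As $C$ does not depend on $n$, the assertion
follows.

Now let $x_1,\dots,x_n$ be disjoint, and put $x=\sum x_i$ and $f=\sum Jx_i$.
Differentiating $\|x_j+tx_i\|^p$ at $t=0$ gives $\langle x_i,Jx_j\rangle=0$ for
$i\ne j$. Hence $\langle x,f\rangle=\|x\|^p$. By Lemma 4.3 and Assertion 2,
$$\|f\|\le\Bigl(\sum\|Jx_i\|^{p'}\Bigr)^{1/p'}=\|x\|^{p-1}.$$
Therefore $f=Jx$. \qed

If $Y$ is a separable $\C$-space and $\mu$ is a Borel probability measure on a
compact metric space, then $L_p(\mu;Y)$ is a separable $\C$-space. So it embeds in
$M$.

\head{Lemma 4.5} {\sl Let $Y\subset M$ be separable and $*$-closed, and let
$T:L_p(\mu;Y)\to M$ be an isometric embedding. Then $Tf*Tg=T(f*g)$, where
$(f*g)(\omega)=f(\omega)*g(\omega)$.}

\pf We have $\|y*z\|^{p-1}\le\|y\|^{p-1}+\|z\|^{p-1}$. By continuity and dominated
convergence, it therefore suffices to consider simple functions $f=\sum1_{A_i}y_i$
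and $g=\sum1_{A_i}z_i$, where $(A_i)$ is a partition. Each map $T_iy=T(1_{A_i}y)$ is a
multiple of an isometric embedding of $Y$, so it preserves $*$. The ranges of the
$T_i$ are disjoint. By Lemma 4.4,
$$JTf+JTg=\sum_i(JT_iy_i+JT_iz_i)=\sum_iJT_i(y_i*z_i)=JT(f*g).$$
\qed

\medskip
{\sl Proof of Theorem} 4.1. Let $E\subset M$ have dimension $n\ge2$. We must show
that $E\in\A_p$. Identify the vector space $E$ with $\R^n$. For $v\in\R^n$ define
$$f_v\in L_p(O(n);\widehat E),\quad f_v(U)=Uv,\qquad
g_v\in L_p(S^{n-1}),\quad g_v(\xi)=c\,\xi\cdot v,$$
where the orthogonal group and the sphere carry their invariant probability
measures. Both $\|f_v\|$ and $\|g_v\|$ are multiples of the Euclidean norm of $v$,
and we choose $c$ so that they are equal. By Proposition 2.4 we may regard the two
function spaces as subspaces of $M$ in such a way that $f_v=g_v$ for all $v$. By
Lemma 4.5, applied to $\widehat E$ and to a line, both subspaces are $*$-closed, and
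in each of them $*$ is computed pointwise.

\smallskip\noindent
Case 1. Let $p=2$. On scalars $*$ is addition, so $f_v*f_w=g_v*g_w=f_{v+w}$. Thus
$Uv*Uw=Uv+Uw$ for almost every $U$, and by continuity for $U=I$. So $J$ is additive
on $E$. This gives the parallelogram law, and $E\in\A_2$.

\smallskip\noindent
Case 2. Let $p\ne2$, and let $W$ be the intersection of the two subspaces. It
contains every $f_v$. It is also a closed subspace of $L_p(S^{n-1})$ whose image
under the duality map of $L_p(S^{n-1})$ is linear. By Calvert \cite{Ca}, such a
subspace is the range of a norm one projection. By Ando \cite{An}, it is then
isometric to a space $L_p(\nu)$.

Let $v_1,\dots,v_n$ be the standard basis of $\R^n$, and let $\eps>0$. Using simple
functions in $L_p(\nu)$, we find disjoint vectors $b_1,\dots,b_m\in W$ and vectors
$h_1,\dots,h_n$ in their span with $\sum_k\|f_{v_k}-h_k\|^p<\eps^p$. By Lemma 4.4,
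$$\sum_it_ib_i=(t_1b_1)*\dots*(t_mb_m),\qquad t\in\R^m.$$
Read this identity in $L_p(O(n);\widehat E)$. For almost every $U$, the vectors
$y_i=b_i(U)$ satisfy
\begin{equation}\label{point}
J\Bigl(\sum_it_iy_i\Bigr)=\sum_i|t_i|^{p-1}({\rm sgn}\,t_i)\,Jy_i ,
\end{equation}
first for rational $t$ and then for all $t$. By (\ref{point}), the function
$\|\sum t_iy_i\|^p$ is smooth on the open positive orthant. The symmetry of its
second derivatives gives
$$t_i^{p-2}\langle y_j,Jy_i\rangle=t_j^{p-2}\langle y_i,Jy_j\rangle,
\qquad i\ne j,\quad t_i,t_j>0.$$
Since $p\ne2$, both sides vanish. Now (\ref{point}) yields
$\|\sum t_iy_i\|^p=\sum|t_i|^p\|y_i\|^p$. So the span of the $b_i(U)$ belongs to
$\A_p$ for almost every $U$.

Choose such a $U$ with $\|Uv_k-h_k(U)\|<\eps$ for all $k$. The linear map
$Uv_k\mapsto h_k(U)$ sends $E$ into a member of $\A_p$. It differs from the inclusion
of $E$ by at most $C_E\eps$, where $C_E$ does not depend on $U$. Hence $E\in\A_p$.

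It remains to recall why $\A_p$ is not an amalgamation class when $p\ge4$ is even
(cf.\ \cite{FLMT}). For $m>p/2$ the sum $\sum_{j=1}^m\cos^p(\theta-\pi j/m)$ does not
depend on $\theta$. Hence suitable multiples $x,y$ of $(\cos(\pi j/m))_j$ and
$(\sin(\pi j/m))_j$ form an orthonormal basis of a Euclidean plane in $\ell_p^m$.
An isometric embedding $T:\ell_p^m\to L_p$ sends the unit vectors to disjointly
supported functions. So the point $(Tx:Ty)$ of the projective line takes, where it
is defined, exactly $m$ essential values. Consequently $\ell_p^m$ and $\ell_p^{m+1}$
cannot be amalgamated over $\ell_2^2$ inside $L_p$. \qed

\sect{5. Ramsey Classes and Fra\"{\i}ss\'e Spaces}

To apply Theorem 4.1 we have to place two copies of a space so that each behaves
as a fiber. It is enough to do this approximately.

\head{Lemma 5.1} {\sl Let $X$ be a Banach space and $\C$ a class. Suppose that for
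every finite set $D$ of unit vectors of $X$, every finite set $P\subset[0,1]^2$ and
every $\eps>0$ there are linear maps $\Phi,\Psi$ from the span of $D$ into a
$\C$-space such that
\begin{itemize}
\item[{\rm(a)}] $\|\Phi x\|$ and $\|\Psi x\|$ are within $\eps$ of $1$ for $x\in D$;
\item[{\rm(b)}] for each $(s,t)\in P$, the number $\|s\Phi x+t\Psi y\|$ varies by at
most $\eps$ as $x$ and $y$ range over $D$.
\end{itemize}
Then $N(X,X)$ is a $\C$-space for some absolute norm $N$ on $\R^2$.}

\pf Pass to the limit in the maps $(x,y)\mapsto\Phi x+\Psi y$. By (b), the limiting
seminorm on $X\times X$ depends only on $\|x\|$ and $\|y\|$. By (a), it agrees with
the norm of $X$ on each factor. \qed

\head{Theorem 5.2} {\sl A class $\C$ is a Ramsey class if and only if $\C=\A_p$ for
some $p\in[1,\infty]$ other than $4,6,8,\dots$.}

\pf The listed classes are Ramsey by \cite{FLMT,BLLM}. Conversely, let $\C$ be a
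Ramsey class.

Amalgamation follows by the argument of Ne\v set\v ril \cite{Ne}. Since any two
members of $\C$ embed in a third, we may start with
$\alpha_1,\alpha_2\in\Emb(E,F)$. Choose $K$ for $E$, $F$ and $\eps<1$. Let $c$ be the
distance to the set $\Emb(F,K)\circ\alpha_1$, truncated at 1. The Ramsey property
gives $\gamma\in\Emb(F,K)$ with $c(\gamma\alpha_2)\le c(\gamma\alpha_1)+\eps=\eps$. So
$\|\gamma'\alpha_1-\gamma\alpha_2\|\le\eps$ for some $\gamma'\in\Emb(F,K)$. Passing
to the limit in the maps $(x,y)\mapsto\gamma'x+\gamma y$, we get an amalgam in $\C$.

Next we verify the hypothesis of Lemma 5.1 for $X=M$. Let $F$ be the span of $D$.
Apply the Ramsey property $r$ times with $E=\R$. This gives $K_r\in\C$ such that,
for any $r$ functions from the unit sphere of $K_r$ to $[0,2]$ which are
1-Lipschitz, some isometric copy of $F$ has a unit sphere on which each of them
oscillates by at most $\eps$.

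Let $K=K_{|P|}$, let $\Lambda$ be a finite $\eps$-net in its unit sphere, and let
$K'=K_{|P||\Lambda|}$. Regard $K$ and $K'$ as subspaces of $M$. There is
$\Psi\in\Emb(F,K')$ such that $\|sx+t\Psi y\|$ varies by at most $\eps$ over
$y\in D$, for each $x\in\Lambda$ and $(s,t)\in P$. For an arbitrary unit vector
$x\in K$ it then varies by at most $3\eps$. Fix $y_0\in D$. There is
$\Phi\in\Emb(F,K)$ such that $\|s\Phi x+t\Psi y_0\|$ varies by at most $\eps$ over
$x\in D$, for each $(s,t)\in P$. This gives (a) and (b), with $7\eps$ in place of
$\eps$.

Thus $\C$ is closed under a cross product, and Theorems 3.5 and 4.1 complete the
proof. \qed

Averaging can take the place of the Ramsey property. Recall that $X$ is
{\it almost transitive} if its isometry group has dense orbits on the unit sphere
$S_X$. It is {\it stable} \cite{KM} if
$\lim_i\lim_j\|x_i+y_j\|=\lim_j\lim_i\|x_i+y_j\|$ for all bounded sequences for
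which both sides exist. We shall use the following variance bound
\cite[Chapter 11]{BLM}. If $\xi_i$ are independent centered random vectors with
finitely many values and $\|\xi_i\|\le1$, and $\zeta=\|\sum\xi_i\|$, then
\begin{equation}\label{var}
{\rm Var}\,\zeta\le8\,\E\zeta+2\sup_{\|f\|\le1}\sum_i\E\langle\xi_i,f\rangle^2 .
\end{equation}

\head{Proposition 5.3} {\sl Let $X$ be an infinite dimensional, superreflexive,
almost transitive space with isometry group $G$. If $G$ is amenable or $X$ is
stable, then some cross product $N(X,X)$ is finitely representable in $X$.}

\pf Fix $D$, $P$ and $\eps$ as in Lemma 5.1, with $(1,0),(0,1)\in P$, and let $n$ be
large. Let $\mathcal F$ consist of the functions on $S_X$ of the form
$$x\mapsto\|sx+z\|\quad(0\le s\le1,\ \|z\|\le2n),\qquad
x\mapsto\langle x,f\rangle^2\quad(\|f\|\le1).$$
Let $\mathcal L$ be the closed absolutely convex hull of $\mathcal F$ for pointwise
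convergence. It is compact and $G$-invariant, and its members are 2-Lipschitz.

\smallskip\noindent
{\sl Assertion} 1. There is a mean $m$, defined on a space of bounded functions on
$G$, such that for each $\phi\in\mathcal L$ the mean of $g\mapsto\phi(gx)$ exists and
does not depend on $x\in S_X$.

By almost transitivity, any mean invariant under right translations will do. Right
translation is norm continuous on the functions $g\mapsto\phi(gx)$, so such a mean
exists if $G$ is amenable.

Suppose that $X$ is stable. By stability and reflexivity, $\mathcal F$ satisfies
Grothendieck's double limit condition. It is therefore relatively weakly compact in
$\ell_\infty(S_X)$, and by Krein's theorem $\mathcal L$ is weakly compact. Hence the
functions $g\mapsto\phi(gx)$ are weakly almost periodic on the discrete group $G$.
Such functions have a two-sided invariant mean by the Ryll-Nardzewski theorem.

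\smallskip\noindent
{\sl Assertion} 2. There is a finitely supported probability measure $\mu$ on $G$,
invariant under $g\mapsto-g$, such that
\begin{equation}\label{mu}
\Bigl|\int\bigl(\phi(gx)-\phi(gy)\bigr)\,d\mu(g)\Bigr|\le\frac1n,\qquad
\int\langle gx,f\rangle^2\,d\mu(g)\le\frac5n
\end{equation}
for all $x,y\in D$, $\phi\in\mathcal L$ and $\|f\|\le1$.

By Dvoretzky's theorem there are unit vectors $e_1,\dots,e_n$ with
$\|\sum a_je_j\|\le2\|a\|_2$. Let $D'=D\cup\{e_1,\dots,e_n\}$. For every family
$(\phi_{xy})\in\mathcal L^{D'\times D'}$, the function
$$g\longmapsto\sum_{x,y\in D'}\bigl(\phi_{xy}(gx)-\phi_{xy}(gy)\bigr)$$
has mean zero, so its infimum is at most 0. The set of these families is compact
and convex. By the minimax theorem, there is a finitely supported probability
measure $\mu$ which gives all these functions an integral of at most $1/n$. This
proves the first inequality for all $x,y\in D'$. It survives the symmetrization of
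$\mu$, because $\mathcal L$ is invariant under $x\mapsto-x$. Finally,
$\sum_j\langle ge_j,f\rangle^2\le4$ for every $g$. Comparing $x$ with each $e_j$ and
averaging over $j$ gives the second inequality.

Now let $g_1,\dots,g_{2n}$ be independent with law $\mu$, and put
$$\Phi_0=g_1+\dots+g_n,\qquad\Psi_0=g_{n+1}+\dots+g_{2n}.$$
Fix $x_0\in D$ and let $a_n=\E\|\Phi_0x_0\|$. Since $\mu$ is symmetric and $X$ has
finite cotype, $a_n\to\infty$. For $x,y\in D$ and $(s,t)\in P$ let
$\zeta=\|s\Phi_0x+t\Psi_0y\|$. Replace $x$ and $y$ by $x_0$ in one summand at a time.
By (\ref{mu}) each step changes the expectation by at most $1/n$, so
$$\bigl|\,\E\zeta-\E\|s\Phi_0x_0+t\Psi_0x_0\|\,\bigr|\le2 .$$
In particular $\E\zeta\le2a_n+2$. By (\ref{var}) and (\ref{mu}),
${\rm Var}\,\zeta\le16a_n+36$.

The number of quadruples $(x,y,s,t)$ does not depend on $n$. So for large $n$,
Chebyshev's inequality gives an outcome in which $|\zeta-\E\zeta|\le\eps a_n/4$ for
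all of them. If also $2/a_n\le\eps/4$, then $\Phi=\Phi_0/a_n$ and $\Psi=\Psi_0/a_n$
satisfy the conditions of Lemma 5.1 for the class of finite dimensional spaces
finitely representable in $X$. \qed

\head{Theorem 5.4} {\sl Let $X$ be a separable Fra\"{\i}ss\'e space. Suppose that at
least one of the following conditions holds.
\begin{itemize}
\item[{\rm(i)}] The isometry group of $X$ is amenable.
\item[{\rm(ii)}] $X$ is not uniformly convex.
\item[{\rm(iii)}] $X$ is stable.
\item[{\rm(iv)}] Some cross product $N(X,X)$ is finitely representable in $X$.
\end{itemize}
Then $X$ is isometric to the Gurarij space or to $L_p$ for some $p\in[1,\infty)$
other than $4,6,8,\dots$.}

\pf We use two facts from \cite[Section 2]{FLMT}. The family $\C$ of finite
dimensional subspaces of a Fra\"{\i}ss\'e space is closed in the Banach--Mazur
distance, and it determines a separable Fra\"{\i}ss\'e space up to isometry.

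If $\alpha_1,\alpha_2\in\Emb(E,X)$, there are surjective isometries $g_k$ with
$g_k\alpha_1\to\alpha_2$. Passing to the limit, we see that $\C$ is an amalgamation
class. If $M$ is not superreflexive, Theorem 3.5 applies. If $M$ is superreflexive,
then $M$ and its subspace $X$ are uniformly convex, so (ii) fails. By Proposition
5.3 condition (iv) holds, and Theorem 4.1 applies. In either case $X$ has the same
finite dimensional subspaces as one of the listed Fra\"{\i}ss\'e spaces. \qed

The listed spaces have extremely amenable isometry groups \cite{GM,GP,BLLM}. We
therefore obtain the following.

\head{Corollary 5.5} {\sl The isometry group of a separable Fra\"{\i}ss\'e space is
amenable if and only if it is extremely amenable. This happens exactly for the
Gurarij space and the spaces $L_p$, $1\le p<\infty$, $p\ne4,6,8,\dots$.}

\medskip
We end with three remarks.
\begin{enumerate}
\item Condition (iv) holds for every Bochner space $L_p(Y)$, and more generally for
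every space containing an isometric copy of an $\ell_p$ sum of two copies of itself.
No construction of this kind can give a new Fra\"{\i}ss\'e space.

\item Theorems 3.5 and 4.1 use only exact amalgamation in a closed class. They do
not use the uniformity in the definition of a Fra\"{\i}ss\'e space.

\item By Theorem 5.4, the question of \cite{FLMT} for real scalars is equivalent to
asking whether (iv) holds for every separable uniformly convex Fra\"{\i}ss\'e space.
Amenability and stability enter our argument only in Assertion 1 of Proposition 5.3.
We do not know how to dispense with them there, even when $X$ is isomorphic to a
Hilbert space.
\end{enumerate}

\end{document}
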